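\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\bfH}{\mathbf H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Gal}{\operatorname{Gal}}
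\newcommand{\den}{\operatorname{den}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lb}{\underline{\beta}}
\newcommand{\ub}{\overline{\beta}}
\newcommand{\lap}{\lessapprox}
\newcommand{\gap}{\gtrapprox}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\title[The optimal gap in trace growth]{The optimal gap in the trace growth of nonuniform lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a non-arithmetic nonuniform lattice of covolume $V$ acting on a real or complex hyperbolic space. We show that the growth exponent of its trace set exceeds the value allowed by bounded clustering by at least a constant times $1/V$. The order $1/V$ is optimal for Fuchsian groups, for Kleinian groups, and in every higher real dimension. For lattices that are not quasi-arithmetic, and in particular in the complex hyperbolic case, the excess is at least $2/9$ whatever the covolume.
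\end{abstract}

\maketitle

\section{Introduction and Statement of the main results}

A set $A\subset\C$ has the \emph{bounded clustering} or \emph{B-C property} if the number of its points in a unit disc is bounded independently of the disc. For a group $\Gamma$ of matrices, let $\Tr(\Gamma)$ be its set of traces and put
\[
\cN_\Gamma(T)=\#\{t\in\Tr(\Gamma): |t|\le T\}.
\]
Subgroups of $\PSL(2,\C)$ are replaced by their preimages in $\SL(2,\C)$.

Luo and Sarnak \cite{LS} established the B-C property for the traces of arithmetic Fuchsian groups. Two converses were then proposed.

\begin{conjecture}[Sarnak \cite{Sa}, Schmutz \cite{Sc}]\label{conj}
A cofinite Fuchsian group $\Gamma$ is arithmetic if
\begin{enumerate}
\item $\Tr(\Gamma)$ has the B-C property, or even if
\item $\cN_\Gamma(T)=O(T)$.
\end{enumerate}
\end{conjecture}

For nonuniform lattices, (1) was proved by Geninska and Leuzinger \cite{GL}, building on \cite{Sc}. Hao \cite{H1} extended it to nonuniform lattices of $\PSL(2,\C)$. In \cite{H2}, Hao showed that a nonuniform Fuchsian lattice with $\cN_\Gamma(T)=o(T\log\log\log T)$ is arithmetic, and asked for analogues in dimension three and higher. Bogachev \cite{B} proved that any Fuchsian or Kleinian lattice with uniformly separated traces is derived from a quaternion algebra. He also reports there that solutions to both parts of Conjecture~\ref{conj} were proposed in machine-assisted work with Kolpakov; nothing from that work is used here. Upper bounds for $\cN_\Gamma$ for certain semi-arithmetic groups are given in \cite{BCDP}.

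This paper determines how far the hypothesis of Hao's theorem can be weakened. Throughout, $G$ is one of the matrix groups
\[
\SL(2,\R),\qquad \SL(2,\C),\qquad \SO_0(n,1)\ (n\ge4),\qquad \SU(n,1)\ (n\ge2).
\]
Up to local isomorphism, these include all simple Lie groups that have non-arithmetic lattices. We call the first three types \emph{real hyperbolic}. Let $F=\R$ for $\SL(2,\R)$ and $\SO_0(n,1)$, let $F=\C$ otherwise, and put $d=\dim_\R F$. The B-C property gives $\cN_\Gamma(T)=O(T^d)$, so we measure the excess by
\[
\lb(\Gamma)=\liminf_{T\to\infty}\frac{\log\cN_\Gamma(T)}{\log T}-d,\qquad
\ub(\Gamma)=\limsup_{T\to\infty}\frac{\log\cN_\Gamma(T)}{\log T}-d.
\]

\begin{mthm}\label{A}
There is $\kappa=\kappa(G)>0$ with the following property. Let $\Gamma$ be a non-arithmetic nonuniform lattice of $G$ with covolume $V$.
\begin{enumerate}
\item We have $\lb(\Gamma)\ge\kappa/V$.
\item If $\Gamma$ is not quasi-arithmetic, which is automatic for $G=\SU(n,1)$, then $\lb(\Gamma)\ge 2/9$. The bound improves to $1/3$ for $\SL(2,\R)$, to $2/5$ for $\SL(2,\C)$, and to $1/4$ for every other $G\neq\SU(2,1)$.
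\end{enumerate}
\end{mthm}

Thus clusters of polynomial size still force arithmeticity, provided that the exponent is below $\kappa/V$. This is best possible up to the value of $\kappa$.

\begin{mthm}\label{B}
Let $G$ be real hyperbolic. There is $\kappa'=\kappa'(G)$ such that, for every sufficiently large $V$, some non-arithmetic nonuniform lattice $\Gamma<G$ of covolume at most $V$ has $O_\Gamma((1+|z|)^{\kappa'/V})$ traces in the unit disc about each $z\in F$. In particular, $\ub(\Gamma)\le\kappa'/V$.
\end{mthm}

Both results rest on an estimate for the excess of an individual lattice. For a fractional ideal $\fa$ of a number field $K$, define its \emph{size} by $|\fa|=(\mathrm N\fa)^{1/[K:\Q]}$; it does not change when $K$ is enlarged. If $\gamma\in G$ has algebraic eigenvalues, let $\fe(\gamma)$ be the fractional ideal they generate, and put $\rho(\gamma)=1/|\fe(\gamma)|$. Since $\det\gamma=1$, we have $1\in\fe(\gamma)$. So $\rho(\gamma)\ge1$, with equality exactly when the eigenvalues are algebraic integers. Let $\lambda(\gamma)$ be the spectral radius, and set
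\[
\theta(\Gamma)=\sup\Big\{\frac{\log\rho(\gamma)}{\log\lambda(\gamma)}:\gamma\in\Gamma\text{ loxodromic}\Big\}.
\]

\begin{mthm}\label{C}
Let $\Gamma<G$ be a nonuniform lattice which is quasi-arithmetic but not arithmetic, and let $\theta=\theta(\Gamma)$. Then
\[
\frac{\theta}{4+3\theta}\le\lb(\Gamma)\le\ub(\Gamma)\le d\,\theta .
\]
\end{mthm}

All three theorems need a cusp, and we prove nothing about cocompact lattices. The constants in Theorem~\ref{A}(2) are not claimed to be optimal.

As in \cite{Sc,GL,H1}, our traces are those of products $gu$ with $u$ in a cusp group. The idea of taking a union of such families and bounding their overlaps by greatest common divisors is from \cite{H2}. To obtain exponents that do not depend on the field of definition, we let $g$ run through essentially a whole ball of $\Gamma$, after moving each element into arithmetic general position at negligible cost. The examples of Theorem~\ref{B} adapt the inbreeding construction of Agol \cite{Ag} and Belolipetsky--Thomson \cite{BT}, see also \cite{Th}. There the mirrors are placed very close together. Here two kinds of mirrors are placed at a distance comparable to the volume.

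Section 2 contains preliminaries and the general position lemma. The lower bounds are proved in Section 3 for Fuchsian and Kleinian groups and in Section 4 for the other groups. Section 5 completes the proofs of Theorems~\ref{A} and~\ref{C}, Section 6 proves Theorem~\ref{B}, and Section 7 gives a corollary.

\section{Definitions, notations, and some preliminaries}

\subsection{Quasi-arithmetic lattices}
Let $N$ be the size of the matrices in $G$, and let $\|\cdot\|$ be the operator norm. Let $\Gamma<G$ be a nonuniform lattice. A loxodromic element has exactly one eigenvalue of modulus greater than $1$. The eigenvalues of the other elements of $\Gamma$ are roots of unity.

The \emph{adjoint trace field} $k$ is generated by the numbers $\tr\Ad\gamma$, where for $\SL(2,F)$ we mean $(\tr\gamma)^2-1$. It is a commensurability invariant \cite{V}, and so is $\theta(\Gamma)$. The nonuniform lattice $\Gamma$ is \emph{quasi-arithmetic} if $k=\Q$ or, when $G=\SL(2,\C)$, if $k$ is imaginary quadratic. Arithmetic lattices are quasi-arithmetic. We use the following known facts.

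\begin{theorem}\label{facts}
Let $\Gamma<G$ be a nonuniform lattice.
\begin{enumerate}
\item If $G\ne\SL(2,\R)$, or if all traces are algebraic, then a conjugate of $\Gamma$ has entries in a number field \cite{GR,MR}.
\item Let $\Gamma$ be quasi-arithmetic. After a conjugation in $\GL(N,F)$, a normal subgroup $\Gamma_0$ of finite index lies in $\SL(N,E)$, where $E=\Q$ if $F=\R$ and $E$ is imaginary quadratic if $F=\C$. Moreover, $\Gamma$ is arithmetic if and only if all eigenvalues of its elements are algebraic integers. \textup{(}See \cite{V,MR}, and \cite{Ti} for the list of isotropic $\Q$-forms.\textup{)}
\item If $G=\SU(n,1)$ and $k=\Q$, then $\Gamma$ is arithmetic \cite[Theorem 1.5]{BFMS}. This rests on the integrality theorem of Esnault and Groechenig.
\item If $G=\SL(2,F)$ or $\SU(2,1)$, then $\#\{\gamma\in\Gamma:\|\gamma\|\le T\}\asymp T^{2d}$ for large $T$ \cite{EM}.
\end{enumerate}
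\end{theorem}

\begin{theorem}[Pila \cite{P}]\label{pila}
An irreducible curve of degree $e\ge2$ in $\C^3$ contains $O_{e,\epsilon}(X^{1/2+\epsilon})$ integer points of norm at most $X$.
\end{theorem}

\begin{theorem}[Shirshov, see {\cite[\S4.2]{R}}]\label{shirshov}
There is $L=L(N)$ with the following property. If all products of at most $L$ elements of a finite set $\Sigma\subset M_N(\C)$ are integral over $\Z$, then the ring generated by $\Sigma$ is a finitely generated $\Z$-module.
\end{theorem}

A \emph{collision} of a function is an ordered pair of arguments, possibly equal, with the same value. By Cauchy--Schwarz, a function on a set of size $A$ with at most $B$ collisions takes at least $A^2/B$ values.

\subsection{Cusps}\label{cusps}
Write $t=t(g)$ for the trace of $g$ and $c=c(g)$ for its lower left entry. In $\SL(2,F)$, let $U$ consist of the matrices $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, so that $\tr(gu(x))=t+cx$.

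For the other groups we use the form $z_0\bar z_n+z_n\bar z_0+\sum_{0<i<n}|z_i|^2$, with matrix $J$. Let $U$ consist of the matrices $u(x,s)$ below, and name the entries of $g$ as shown:
\[
u(x,s)=\begin{pmatrix}1&-x^*&is-|x|^2/2\\0&I&x\\0&0&1\end{pmatrix},\qquad
g=\begin{pmatrix}a&*&*\\p&*&*\\c&q^*&*\end{pmatrix}.
\]
Here $x,p,q\in F^{n-1}$ and $s\in\R$, with $s=0$ if $F=\R$. If $c\ne0$, then
\begin{equation}\label{trace}
\tr(gu)=t+c\,f_g(u),\qquad f_g(u(x,s))=is-\frac{|x|^2}{2}+\frac{q^*x-x^*p}{c}.
\end{equation}

Suppose that $\Gamma$ has algebraic entries. For lower bounds on $\lb$ we may conjugate $\Gamma$ and pass to a subgroup of finite index. So we may assume the following.
\begin{itemize}
\item $\Gamma$ meets both $U$ and its transpose $U^-$ in lattices.
\item $\Gamma\subset\SL(N,\cO_K[1/S])$, where $K\subset\C$ is a finite Galois extension of $\Q$ and $S$ is a finite set of rational primes.
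\item The complex Zariski closure $\bfH$ of $\{(g^\tau)_{\tau\in\Gal(K/\Q)}:g\in\Gamma\}$ is connected.
\end{itemize}
We regard $\Gamma$ as a subgroup of $\bfH$ and write points of $\bfH$ as $(h_\tau)$. The coordinates $x$ of the elements of $\Gamma\cap U$ form a lattice $\Lambda$. For $\SU(n,1)$, let $u(0,s_0)$ generate the centre of $\Gamma\cap U$. For $\SO_0(n,1)$, put $s_0=0$.

Let $G_\C$ be the complex Zariski closure of $G$ in $\SL(N,\C)$. Its Lie algebra is simple, and each coordinate projection maps $\bfH$ onto $G_\C$ by Borel density.

\begin{lemma}\label{goursat}
If $\sigma\in\Gal(K/\Q)$ is nontrivial on $k$, then $h\mapsto(h_{\rm id},h_\sigma)$ maps $\bfH$ onto $G_\C\times G_\C$.
\end{lemma}
\begin{proof}
Otherwise the Lie algebra of the image is the graph of an automorphism, by Goursat's lemma. Then $\Ad g$ and $\Ad g^\sigma$ are conjugate for all $g\in\Gamma$, and $\sigma$ fixes $k$.
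\end{proof}

Let $\fm(g)$ be the fractional ideal generated by the entries of $g$. It contains $1$ and is supported over $S$. Put
\[
\den(g)=1/|\fm(g)|,\qquad H(g)=\den(g)\max_\tau\|g^\tau\|,\qquad \fq(g)=c(g)\,\fm(g)^{-1}\subset\cO_K .
\]
The functions $\den$ and $H$ are submultiplicative. At each prime the eigenvalues are bounded by the largest entry, so
\begin{equation}\label{rhoden}
\rho(g)^j\le\den(g^j)\qquad(j\ge1).
\end{equation}

\begin{lemma}\label{height}
We have $\log H(g)\ll1+\log\|g\|$ on $\Gamma$. In particular $\theta(\Gamma)<\infty$.
\end{lemma}
\begin{proof}
Remove from the symmetric space an invariant family of horoballs at mutual distance at least $1$, leaving a cocompact set $Y$. Fix $o\in Y$. Cut the geodesic $[o,go]$ into $O(1+\log\|g\|)$ segments with ends in $Y$, each of which has length at most $1$ or has both ends on one horosphere. Approximating the ends by orbit points, we write $g$ as a product with one factor for each segment. Each factor has the form $huh'$, where $h,h'$ lie in a fixed finite set and $u$ lies in one of finitely many unipotent cusp groups. The entries of $u$ are fixed polynomials in its integer Malcev coordinates, so $\log H(u)\ll1+\log\|u\|$. This is bounded by a constant times one plus the length of the segment. Summing over the segments proves the lemma.
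\end{proof}

\subsection{General position}\label{general}
Fix $\epsilon>0$, and let $C$ be a large parameter. We write $A\lap B$ if $A\le C^{O(\epsilon)}B$ for all large $C$, where the implied constant does not depend on $\epsilon$ or $C$. At the end of each argument we let $\epsilon\to0$.

By the divisor bound, a nonzero integral ideal of norm at most $C^{O(1)}$ has $C^{o(1)}$ divisors. Call $z\in K$ \emph{small} if all its conjugates have modulus $\lap1$ and $rz\in\cO_K$ for a positive integer $r\lap1$. There are $\lap1$ small numbers.

Let $\psi$ be a linear form on $M_N$ with coefficients in $\cO_K$, and let $\sigma\in\Gal(K/\Q)$. Call $(\psi,\sigma)$ \emph{transverse} if the equations $c(h_{\rm id})=\psi(h_\sigma)=0$ define a subset of codimension at least $2$ in $\bfH$.

\begin{lemma}\label{GP}
Let $G$ be $\SL(2,F)$, $\SO_0(n,1)$ or $\SU(2,1)$. Fix finitely many transverse pairs $(\psi_i,\sigma_i)$ and a proper closed subset $Z\subset\bfH$. There is a set of $\lap1$ pairs $(y,y')\in\Gamma^2$, with $H(y^{\pm1}),H(y'^{\pm1})\lap1$, such that the following holds. For each $g_0\in\Gamma$ with $\|g_0\|\ll C$, one of the elements $g=yg_0y'$ satisfies:
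\begin{enumerate}
\item[(a)] $g\notin Z$, and $\|g^\tau\|\lap|c(g)^\tau|$ for all $\tau$;
\item[(b)] the part of $\fq(g)$ over $S$ and the ideals $\fq(g)+\psi_i(g^{\sigma_i})\fm(g^{\sigma_i})^{-1}$ have size $\lap1$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Step 1.} There is a polynomial map $w\colon\Z\to\Gamma\cap U^-$ with $w(0)=I$ such that the entries of its first column are linearly independent polynomials, and likewise for its last row.

For $\SL(2,F)$ and $\SU(2,1)$, take the powers of a regular unipotent element. For $\SO_0(n,1)$, take $w(l)=\prod_{i=1}^{n-1}w_i^{\,l^i}$, where the $w_i$ form a basis of $\Gamma\cap U^-$. Its first column and its last row each span $1,l,\dots,l^{n-1}$ and a polynomial of degree $2n-2$.

Let $b$ exceed the degree of $w$. For $g_1\in\Gamma$ put
\[
g(l)=w(l^b)\,g_1\,w(l),\qquad P(l)=c(g(l)),\qquad P_i(l)=\psi_i(g(l)^{\sigma_i})\qquad(l\in\Z).
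\]
These are polynomials over $K$ of degree at most a constant $e$. By the choice of $w$ and $b$, the entries of $g_1$ are fixed linear combinations of the coefficients of $P$. Since $w(l)$ has bounded denominators, $r\,\fm(g(l))\subset\fm(g_1)$ for a fixed integer $r\geq1$.

\textbf{Step 2.} We choose $g_1$. The map $w$ extends to a polynomial map $\C\to\bfH$. Consider the points $w(l^b)^{-1}hw(l)^{-1}$ with $l\in\C$ and $c(h_{\rm id})=\psi_i(h_{\sigma_i})=0$ for some $i$. By transversality they lie, together with $Z$, in a proper closed set $Z'\subset\bfH$. Since $\Gamma$ is dense, $\bigcap_{\gamma\in\Gamma}\gamma^{-1}Z'$ is empty, and finitely many terms already have empty intersection. So we can take $g_1=\gamma g_0\notin Z'$ with $\gamma$ in a fixed finite set. Then $P$ and $P_i$ have no common complex root, and $g(l)\in Z$ for only $O(1)$ values of $l$.

\textbf{Step 3.} We choose $l\in[1,C^\epsilon]$. By Lagrange interpolation at any $e+1$ integers in this range, the entries of $g_1$ are linear combinations of the corresponding values of $P$, with small coefficients. Hence the inequalities in (a) fail for only $O(1)$ values of $l$.

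By Lemma~\ref{height}, there is a positive integer $m\le C^{O(1)}$ that clears the denominators of $P$, of the $P_i$ and of all $g(l)$. The $i$th ideal in (b) contains $mP(l)$ and $mP_i(l)$. Hence it contains the resultant of $mP$ and $mP_i$, or $mP$ itself if $P$ is constant. Multiply together the norms of these nonzero numbers and a suitable power of $\prod_{p\in S}p$. We get a positive integer $R\le C^{O(1)}$, independent of $l$, that lies in all the ideals in (b) whenever $P(l)\neq0$.

It is now enough to show that $\fd(l)=\fq(g(l))+(R)$ has size $\lap1$ for most $l$. If an ideal $\fd$ equals $\fd(l)$ for $e+1$ values of $l$, then interpolation gives $r'\fm(g_1)\subset\fd\,\fm(g_1)$ for a positive integer $r'\lap1$. So $|\fd|\lap1$. Since $R$ has $C^{o(1)}$ ideal divisors, the other ideals account for only $C^{o(1)}$ values of $l$. Thus some $l$ satisfies (a) and (b), and we take $(y,y')=(w(l^b)\gamma,w(l))$.
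\end{proof}

Apply the lemma to a set of $A$ elements $g_0$. There are $(\log C)^{O(1)}$ possibilities for $\fm(g)$ and for the dyadic ranges of the norms $\|g^\tau\|$. So we obtain a set $\cG$ of $\gap A$ elements $g=yg_0y'$ that satisfy (a) and (b) and share the pair $(y,y')$, the ideal $\fm=\fm(g)$ and these dyadic ranges. We call $\cG$ a \emph{general family}. If $g,g'\in\cG$ and $z$ is an entry of $g'$, then
\begin{equation}\label{ratio}
z/c(g)\in\fq(g)^{-1},\qquad |(z/c(g))^\tau|\lap1\ \text{ for all }\tau .
\end{equation}

For $\SL(2,F)$ and $\SU(2,1)$, a given first column occurs for $\lap1$ members of $\cG$. Indeed, two such members satisfy $g'=gu$ with $u\in\Gamma\cap U$. Comparing last rows and using \eqref{ratio} gives $\|u\|\lap1$.

\section{Fuchsian and Kleinian groups}

In this section $G=\SL(2,F)$. Write $g=\left(\begin{smallmatrix}a&b\\c&t-a\end{smallmatrix}\right)$, with primes for the entries of $g'$. The pair $(2a-t,{\rm id})$ is transverse, and we include it whenever we form a general family. Thus $\fr(g)=(c,2a-t)\fm^{-1}$ has size $\lap1$.

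\begin{lemma}\label{cong}
Let $\cG$ be a general family and $g\in\cG$. Let $\fa$ be a fractional ideal with $c\in\fa\subset\fm$. As $g'$ runs over the members of $\cG$ with $c'\in\fa$ and $t'-t\in\fa$, the entry $a'$ lies in $\lap1$ cosets of $\fa\,\fr(g)^{-1}$.
\end{lemma}
\begin{proof}
Since both determinants equal $1$,
\[
(a'-a)(a'+a-t)=a'(t'-t)+bc-b'c'\in\fa\fm .
\]
Fix a prime $\fp$, and let $v$ denote the $\fp$-adic valuation minus that of $\fm$. The two factors on the left have $v\ge0$, and the sum of their values is at least $v(\fa)$. They differ by $2a-t$, so the smaller value is at most $v(2a-t)$. The larger value is therefore at least $v(\fa)-v(2a-t)$. It is also at least $0\ge v(\fa)-v(c)$.

So, locally at $\fp$, the entry $a'$ is congruent to $a$ or to $t-a$ modulo $\fa\,\fr(g)^{-1}$. Both congruences hold if $\fp\nmid\fa\fm^{-1}$. As $\fa\fm^{-1}$ divides $\fq(g)$, the divisor bound finishes the proof.
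\end{proof}

\subsection{Step one: $\Gamma$ is not quasi-arithmetic}

\begin{lemma}\label{sl2irr}
If $\Gamma$ is not quasi-arithmetic, then $\lb(\Gamma)\ge d/(2d+1)$.
\end{lemma}
\begin{proof}
First suppose that the entries are algebraic, and normalize so that $1\in\Lambda$. Take $I\neq w\in\Gamma\cap U^-$. Products of squares have traces in $k$ \cite{MR}, so $\tr(u(x)^2w^2)=2+4c(w)x\in k$ for all $x\in\Lambda$. Hence $\Q\Lambda\subset k$. The inclusion is proper because $\Gamma$ is not quasi-arithmetic. So there is $\alpha\in k^\times$ with
\begin{equation}\label{dual}
\operatorname{Tr}_{k/\Q}(\alpha z)=0\qquad\text{for all }z\in\Q\Lambda .
\end{equation}

By Lemma~\ref{goursat}, the pair $(c,\sigma)$ is transverse for each $\sigma$ that is nontrivial on $k$. Using these pairs, form a general family $\cG$ from the ball of radius $C$. Then $C^{2d}\lap|\cG|\ll C^{2d}$.

\begin{claim}
Each affine $\Q$-space $t+c\,\Q\Lambda$ arises from $\lap1$ members of $\cG$.
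\end{claim}

Fix $g$ and write $\fq=\fq(g)$. If $g'$ gives the same space, let $z$ be $c'/c$ or $(t'-t)/c$. Then $z\in\Q\Lambda\cap\fq^{-1}$. By \eqref{dual}, $z$ is a fixed linear combination of conjugates $z^\sigma$ with $\sigma$ nontrivial on $k$. So a fixed integer multiple of $z$ lies in
\[
\fq^{-1}\cap\sum_\sigma(\fq^\sigma)^{-1}\subset\prod_\sigma(\fq+\fq^\sigma)^{-1}.
\]
By Lemma~\ref{GP}(b) and \eqref{ratio}, $z$ is small. Thus there are $\lap1$ choices for $(t',c')$.

Among the members with this trace and this lower left entry, Lemma~\ref{cong} with $\fa=(c')$ puts the upper left entry in $\lap1$ cosets of $c'\fr(g')^{-1}$. Two such entries in one coset differ by $c'$ times a small number. Since $(a',t',c')$ determines $g'$, the claim follows.

Keep one member of $\cG$ for each affine space, and let $X=C^{2d}$. Consider the traces $t+cx$ with $g\in\cG$, $x\in\Lambda$ and $|x|\le X$. Two different affine spaces meet in dimension at most $d-1$. So the number of collisions is
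\[
\ll|\cG|X^d+|\cG|^2X^{d-1}\ll|\cG|X^d .
\]
We obtain $\gap C^{2d(d+1)}$ traces of modulus $\lap C^{2d+1}$. This proves the lemma for algebraic entries.

It remains to treat $\Gamma<\SL(2,\R)$ with a transcendental trace $t_0$. We may assume that $\Gamma$ is torsion-free. Extend $t_0$ to a transcendence basis of the field generated by the entries, and move this basis to nearby real algebraic numbers. The implicit function theorem gives a homomorphism $\pi$ from the ring generated by the entries to $\overline\Q\cap\R$. We can take it arbitrarily close to the inclusion on generators, with $\pi(t_0)^2\notin\Q$.

Parabolic elements keep their traces, so $\pi(\Gamma)$ is a nearby point of the Teichm\"uller space of $\Gamma$. It is not quasi-arithmetic. If it is close enough, then $\lambda(\gamma)\le\lambda(\pi\gamma)^{1+\epsilon}$ for all $\gamma$. Elements whose images have different traces have different traces themselves. Hence $\cN_\Gamma(T^{1+\epsilon}+2)\ge\cN_{\pi(\Gamma)}(T)$, and the algebraic case applies.
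\end{proof}

\subsection{Step two: $\Gamma$ is quasi-arithmetic}

\begin{lemma}\label{sl2rat}
If $\Gamma$ is quasi-arithmetic and $\theta=\theta(\Gamma)>0$, then $\lb(\Gamma)\ge d\theta/(4+3\theta)$.
\end{lemma}
\begin{proof}
By Theorem~\ref{facts}(2) we may take $K=E$. After a diagonal conjugation, $\cO_E\subset\Lambda$. For $z\in E^\times$ the size of $(z)$ is $|z|$. So a coset of a fractional ideal $\fb$ has $\ll1+(X/|\fb|)^d$ points of modulus at most $X$.

Fix a loxodromic $\gamma_0$ with $\rho(\gamma_0)=\lambda(\gamma_0)^{\theta_0}$ and $\theta_0>0$. For large $j$ put
\[
\gamma=\gamma_0^j,\qquad R=\lambda(\gamma),\qquad M=R^{\theta_0},\qquad D=RM,\qquad C=RD .
\]
Then $\|\gamma\|\asymp R$, and $\den(\gamma)\ge M$ by \eqref{rhoden}.

Let $r$ be the number of primes of $E$ over $S$. By Zariski density, choose $3r+1$ elements $\eta\in\Gamma$, any four of which are linearly independent. Write $\|\cdot\|_\fp$ for the largest $\fp$-adic absolute value of an entry. For the matrix units $E_{il}$ and any $\delta$, we have $\max_{i,l}\|\gamma E_{il}\delta\|_\fp=\|\gamma\|_\fp\|\delta\|_\fp$. So, for each $\fp$ over $S$, the bound $\|\gamma\eta\delta\|_\fp\gg\|\gamma\|_\fp\|\delta\|_\fp$ fails for at most three of the $\eta$. Hence for each $\delta\in\Gamma$ some $\eta$ satisfies
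\[
\den(\gamma\eta\delta)\gg M\den(\delta).
\]

Let $\delta$ run over the ball of radius $D$. We obtain a general family $\cG$ of $\gap D^{2d}$ elements $g=y\gamma\eta\delta y'$. We may assume that they also share $\eta$ and the ideal $\fn=\fm(\delta y')$. Then
\begin{equation}\label{gain}
|\fn|/|\fm|\gap M .
\end{equation}

\begin{claim}\label{gcd}
For each $g\in\cG$, the sum of $|(c,c')|^d$ over those $g'\in\cG$ for which $t'-t$ lies in the ideal $(c,c')$ is $\lap|\cG|M^{-d}$.
\end{claim}

There are $\lap1$ possible ideals $\fa=(c,c')$, because $\fa\fm^{-1}$ divides $\fq(g)$. Fix one of them. We have $|\fa|\le|c|\lap C$, and we may assume that $|\fa|>1/M$.

By Lemma~\ref{cong}, the relevant $g'$ fall into $\lap1$ classes, within each of which the first columns agree modulo $\fa\,\fr(g)^{-1}$. Let $v'$ be the first column of $\delta'y'$. It has entries in $\fn$ and norm $\lap D$, and the first column of $g'$ is $y\gamma\eta\, v'$. The fixed matrix $y\gamma\eta$ lies in $\SL(2,\cO_E[1/S])$. So within a class the vectors $v'$ agree modulo the ideal $\fb$ that equals $\fn$ over $S$ and equals $\fa\,\fr(g)^{-1}$ elsewhere. By Lemma~\ref{GP}(b) and \eqref{gain},
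\[
|\fb|\gap|\fn|\,|\fa\fm^{-1}|\gap M|\fa| .
\]
Each first column occurs $\lap1$ times. The contribution of $\fa$ is therefore
\[
\lap|\fa|^d\Big(1+\Big(\frac{D}{M|\fa|}\Big)^{2d}\Big)\lap C^d+D^{2d}M^{-d}=2D^{2d}M^{-d}.
\]
This proves the claim.

Choose $C_1\lap C$ such that $C_1\lap|c|$ and $\|g\|\lap C_1$ throughout $\cG$. Put $T=C^2M$ and $X=T/C_1$. Consider the traces $t+cx$ with $g\in\cG$, $x\in\cO_E$ and $|x|\le X$. They have modulus $\lap T$.

A collision $t+cx=t'+c'x'$ forces $t'-t\in\fa=(c,c')$ and determines $x$ modulo $c'\fa^{-1}$. By Claim~\ref{gcd}, the number of collisions is
\[
\lap|\cG|^2\Big(1+\Big(\frac{X}{C_1M}\Big)^d\Big).
\]
Since $X^2\gap TM$, there are $\gap\min\{X^{2d},(TM)^d\}\gap(TM)^d$ different traces. As $T=R^{4+3\theta_0}$ and $R$ runs through a geometric progression, $\lb(\Gamma)\ge d\theta_0/(4+3\theta_0)$. Let $\theta_0\to\theta$.
\end{proof}

\section{Lattices in higher dimensions}

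In this section $G=\SO_0(n,1)$ or $\SU(n,1)$, and $\Gamma$ is normalized as in \S\ref{cusps}.

\subsection{Prestep: the span of a family of traces}
For $g\in\Gamma$ with $c(g)\ne0$, let $W_g\subset K$ be the $\Q$-span of the values $f_g(u)$, $u\in\Gamma\cap U$, defined in \eqref{trace}.

We have $u(x,s)u(x',s')=u(x+x',s+s'-\operatorname{Im}x^*x')$, and commutators show that $2\operatorname{Im}x^*x'\in s_0\Z$ on $\Lambda$. So, modulo $\Q is_0$, the value $f_g(u(x,s))$ depends only on $x\in\Lambda$. It equals $-|x|^2/2$ plus an additive function of $x$.

\begin{lemma}\label{span}
If $k\ne\Q$, there is a proper closed set $Z\subset\bfH$ such that $c(g)\ne0$ and $\dim_\Q W_g\ge d+1$ for all $g\in\Gamma\setminus Z$.
\end{lemma}
\begin{proof}
Fix $u_1=u(x_1,s_1)\in\Gamma$ with $x_1\ne0$. Since $f_g(u_1)+f_g(u_1^{-1})=-|x_1|^2$, each $W_g$ contains $W_0=\Q|x_1|^2+\Q is_0$. This is a $\Q$-form of the real vector space $F$. Choose $\sigma$ nontrivial on $k$. There are $\alpha,\alpha'\in\C$ with $z^\sigma=\alpha z+\alpha'\bar z$ for all $z\in W_0$. If $\dim W_g=d$, then
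\[
f_g(u_1)^\sigma=\alpha f_g(u_1)+\alpha'\,\overline{f_g(u_1)} .
\]
The right side is a rational function of $g\in G_\C$, because $\bar g=J(g^{-1})^{\mathsf T}J$. The left side is the rational function $\tr(h(u_1^\sigma-I))/c(h)$ of $h=g^\sigma$. It is not constant, because $G_\C$ spans $M_N(\C)$ and $x_1\ne0$. By Lemma~\ref{goursat}, clearing denominators gives a nontrivial equation on $\bfH$. Let $Z$ be its zero set together with $\{c(h_{\rm id})=0\}$.
\end{proof}

\subsection{Step one: $\Gamma$ is not quasi-arithmetic}

\begin{lemma}\label{highirr}
If $k\ne\Q$ and $G\ne\SU(2,1)$, then $\lb(\Gamma)\ge1/4$.
\end{lemma}
\begin{proof}
Here $\Lambda$ has rank at least $3$. Fix $g\in\Gamma\setminus Z$. The space $W_g/\Q is_0$ has dimension at least $2$. Choose two independent $\Q$-valued linear forms on it, the first close to the real part. Composing them with $f_g$ gives linearly independent polynomials $f_1,f_2$ on $\Lambda$ of degree at most $2$. Both vanish at $0$, and the quadratic part of $f_1$ is definite. Restrict them to a sublattice of rank $3$ on which they remain independent.

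Every level set of $f_1$ is an irreducible quadric, and $f_2$ is not constant on it. So the fibres of $(f_1,f_2)$ are curves of degree at most $4$. Their real points form a bounded set, so a line contained in a fibre has at most one real point. By Theorem~\ref{pila}, $(f_1,f_2)$ takes $\gg X^{5/2-\epsilon}$ values on $|x|\le X$.

Each $x$ comes with $\gg X^{2(d-1)}$ values of $s$ such that $|s|\le X^2$. This gives $\gg X^{2d+1/2-\epsilon}$ traces of modulus $\ll X^2$.
\end{proof}

For $\SU(2,1)$ a single element $g$ supplies only $O(T^2)$ traces up to $T$, so we again use a general family.

\begin{lemma}\label{su21}
If $k\ne\Q$ and $G=\SU(2,1)$, then $\lb(\Gamma)\ge2/9$.
\end{lemma}
\begin{proof}
The pair formed by $c$ and complex conjugation is transverse. Indeed $\overline{c(g)}=c(g^{-1})$, and the equations $c(h)=c(h^{-1})=0$ define in $\SL(3,\C)$ the union of two parabolic subgroups of codimension $2$.

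Using this pair and the set $Z$ of Lemma~\ref{span}, form a general family $\cG$ from the ball of radius $C$. Then $C^4\lap|\cG|\ll C^4$. For $\fq=\fq(g)$, the ideal $\fq^{-1}\cap\bar\fq^{-1}$ is the inverse of an integral ideal of size $\lap1$.

Let $X=C^4$. We count the collisions $\tr(gu)=\tr(g'u')$ among the $\asymp|\cG|X^4$ pairs $(g,u)$ with $g\in\cG$, $u=u(x,s)\in\Gamma$, $|x|\le X$ and $|s|\le X^2$.

\emph{Case 1: $c'/c\notin\R$.} Fix $g$ and $g'$. Since $\dim W_g\ge3$, there is a $\Q$-linear map $K\to\Q$ that kills $ics_0$ and $ic's_0$ but does not kill $cW_g$. Apply it to the collision. It equates a nonconstant polynomial in $x\in\Lambda\cong\Z^2$, of degree at most $2$, to a function of $x'$. So there are $O(X^3)$ pairs $(x,x')$. Each determines $(s,s')$, since $ic$ and $ic'$ are independent over $\R$. This case contributes $O(|\cG|^2X^3)=O(|\cG|X^4)$ collisions.

\emph{Case 2: $c'/c\in\R$.} We show that each $(g,u)$ collides with $\lap1$ pairs $(g',u')$. The real number $c'/c$ lies in $\fq^{-1}\cap\bar\fq^{-1}$, so it is small by \eqref{ratio}. We may therefore fix $c'$, and with it $\fq'=c'\fm^{-1}$.

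The Bruhat decomposition of $g'$ is $u(p'/c',*)\,w\,u(-q'/\bar c',*)$, where $w$ is antidiagonal with entries $1/\bar c'$, $-\bar c'/c'$, $c'$ from top to bottom. Put $\xi'=q'/\bar c'-p'/c'$. Then \eqref{trace}, applied to $w$, gives
\[
\operatorname{Re}\frac{\tr(g'u')}{c'}=-\operatorname{Re}\frac{\bar c'}{c'^2}-\frac{|x'-\xi'|^2}{2}.
\]
So $z\bar z$ is determined, where $z=x'-\xi'\in K$.

The conjugates of $z$ are at most $C^{O(1)}$, and $z$ has a denominator at most $C^{O(1)}$ that depends only on $c'$. If $z\ne0$, the divisor bound leaves $\lap1$ choices for the ideal $(z)$. The unit theorem leaves $(\log C)^{O(1)}$ admissible generators for each. So there are $\lap1$ choices for $z$. As $|\xi'|\lap1$, there are $\lap1$ choices for $(x',\xi')$.

Now let $g',g''\in\cG$ share $c'$ and $\xi'$. Then $(p'-p'')/c'=(q'-q'')/\bar c'$ lies in $\fq'^{-1}\cap\bar\fq'^{-1}$, so it is small. If also $p'=p''$, then $(a'-a'')/c'$ is purely imaginary, because the first columns are isotropic. So this number is small too. Hence there are $\lap1$ choices for the first column of $g'$, and so for $g'$. Finally, the trace determines $s'$.

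In total there are $\lap|\cG|X^4$ collisions. We obtain $\gap C^{20}$ traces of modulus $\lap CX^2=C^9$, and $20/9=2+2/9$.
\end{proof}

\subsection{Step two: $\Gamma$ is quasi-arithmetic}

\begin{lemma}\label{highrat}
If $G=\SO_0(n,1)$, $k=\Q$ and $\theta=\theta(\Gamma)>0$, then $\lb(\Gamma)\ge\theta/(3+2\theta)$.
\end{lemma}
\begin{proof}
By Theorem~\ref{facts}(2), we may assume that all traces are rational. Put $m=n-1\ge3$. For $g\in\Gamma$ with $c\ne0$, write $f_g(x)=-|x|^2/2+L_g(x)$, where $L_g(x)=(q-p)\cdot x/c$. By \eqref{trace}, both $c|x|^2$ and $cL_g(x)$ are rational on $\Lambda$. So there is a fixed $\nu\in K^\times$ such that, for all such $g$,
\[
\Lambda\cdot\Lambda\subset2\nu\Z,\qquad c\nu\in\Q,\qquad L_g(\Lambda)\subset\nu\Q .
\]

Fix a nonzero $x_1\in\Lambda\cap\cO_K^m$ and put $\psi(g)=(q-p)\cdot x_1$. The pair $(\psi,{\rm id})$ is transverse. To see this, note that the first column maps the hypersurface $\{c=0\}\subset G_\C$ onto the set of nonzero isotropic vectors with last coordinate $0$. That set is irreducible because $m\ge3$, and the fibres are cosets of a connected group. So the hypersurface is irreducible. It contains the element of $U^-(\C)$ with any isotropic parameter $x\in\C^m$, and $\psi$ is nonzero there when $x\cdot x_1\ne0$.

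Take $\gamma_0,\theta_0,\gamma,R,M$ as in the proof of Lemma~\ref{sl2rat}. Apply Lemma~\ref{GP} to $g_0=\gamma$ with $C=R$. The resulting element $g$ satisfies
\[
\|g\|\lap R\lap|c|,\qquad |(c,\psi(g))|\lap|\fm(g)|\lap1/M .
\]
Let $\Lambda_1=\{h\in\Lambda:L_g(h)\in\nu\Z\}$. The group $\Lambda/\Lambda_1$ is cyclic, of order $D$ say. Then $D\psi(g)\in c\nu\Z$, so the ideal $D\cdot(c,\psi(g))$ is contained in $c\cdot(1,\nu)$. Since $c\nu\in\Q$, the latter ideal has size $\asymp|c|$. Therefore
\[
D\gap RM=:X .
\]

We count the collisions $f_g(x+h)=f_g(x)$ in the ball of radius $X$ of $\Lambda$. Those with $h=0$ number $O(X^m)$. The equation reads $x\cdot h=L_g(h)-|h|^2/2$, which forces $h\in\Lambda_1$.

Write $h=jh_0$ with $j\geq 1$ and $h_0$ primitive. The lattice $\Lambda\cap h_0^\perp$ has covolume $\asymp|h_0|$ and contains $m-1$ independent vectors of length $\ll|h_0|\ll X$. So each $h\neq0$ admits $\ll X^{m-1}/|h_0|$ values of $x$.

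The vector $h_0$ lies in $\Lambda_j=\{v\in\Lambda:jv\in\Lambda_1\}$, which has index at least $D/j$. A ball of radius $Y\geq1$ about $0$ contains $\ll jY^m/D+Y^{m-1}$ points of $\Lambda_j$. The first term applies if these points span $\R^m$, and the second applies otherwise. Summing dyadically over $|h_0|\le2X/j$, we find that the number of collisions is
\[
\ll X^m+X^{m-1}\sum_{j\ll X}\Big(\frac jD\Big(\frac Xj\Big)^{m-1}+\Big(\frac Xj\Big)^{m-2}\Big)\lap X^{2m-3}.
\]
Hence there are $\gap X^3=R^{3+3\theta_0}$ traces of modulus $\lap RX^2=R^{3+2\theta_0}$. Let $\theta_0\to\theta$.
\end{proof}

\section{Proofs of Theorems~\ref{A} and~\ref{C}}

In the next two lemmas $\Gamma$ is quasi-arithmetic, and $\Gamma_0$ and $E$ are as in Theorem~\ref{facts}(2). The $E$-span of $\Gamma_0$ is $M_N(E)$, so $\Gamma$ acts on $M_N(E)$ by conjugation.

\subsection{The upper bound}

\begin{lemma}\label{upper}
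For every $\epsilon>0$, the unit disc about $z\in F$ contains $O((1+|z|)^{d\theta(\Gamma)+\epsilon})$ traces. If $\Gamma$ is arithmetic, it contains $O(1)$ traces.
\end{lemma}
\begin{proof}
By the Skolem--Noether theorem, each of the finitely many cosets of $\Gamma_0$ lies in $\mu\GL(N,E)$ for an algebraic scalar $\mu$. Fix a coset, and let $\gamma$ be an element of it whose trace lies in the disc. Then $\lambda(\gamma)\ll1+|z|$, so $|\fe(\gamma)|\gg(1+|z|)^{-\theta(\Gamma)}$.

Let $a_i\in E$ be the $i$th elementary symmetric function of the eigenvalues of $\gamma/\mu$. The ideal $(\mu^{-1}\fe(\gamma))^{N!}$ is generated by the numbers $a_i^{N!/i}$. So it comes from an ideal of $E$ supported on a fixed finite set of primes. Since $1\in\fe(\gamma)$, there are $O((1+|z|)^\epsilon)$ possibilities for $\fe(\gamma)$. There is only one if $\Gamma$ is arithmetic.

Two different traces with the same ideal $\fe$ differ by a nonzero element of $\mu E\cap\fe$, whose modulus is $\gg|\fe|$. The lemma follows.
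\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
By Theorem~\ref{facts}, $G$ is real hyperbolic and $\theta>0$. The lower bound follows from Lemmas~\ref{sl2rat} and~\ref{highrat}, and the upper bound from Lemma~\ref{upper}.
\end{proof}

\subsection{A short element with a non-integral eigenvalue}

\begin{lemma}\label{volume}
Let $G$ be real hyperbolic, and let $\Gamma$ be quasi-arithmetic but not arithmetic, with covolume $V$. Then $\theta(\Gamma)\gg_G1/V$.
\end{lemma}
\begin{proof}
All constants in this proof depend only on $G$. By the Kazhdan--Margulis theorem, $V\gg1$.

The action on $M_N(E)$ is a rational representation of dimension $dN^2$ with central kernel. The eigenvalues of $\gamma$ in it are the ratios of the eigenvalues of $\gamma$, together with their complex conjugates. This has three consequences.
\begin{itemize}
\item Finite subgroups of $\Gamma$ have bounded order, by Minkowski's theorem.
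\item The eigenvalues of $\gamma$ have bounded degree. So $\rho(\gamma)>1$ implies $\rho(\gamma)\ge\rho_0$ for a constant $\rho_0>1$.
\item A loxodromic $\gamma$ with $\rho(\gamma)=1$ has translation length at least a constant $\ell_0>0$. Indeed, there are only finitely many monic integer polynomials of degree $dN^2$ with all roots of modulus at most $2$.
\end{itemize}
It is enough to find a loxodromic $\gamma$ with $\rho(\gamma)>1$ and translation length $O(V)$. So we may assume that no loxodromic element has translation length below $\ell_0$.

Fix $\eta>0$ smaller than $\ell_0$ and than the Margulis constant of the hyperbolic space $\Hyp^n$ on which $G$ acts. For each cusp point $\xi$, let $B_\xi$ be the horoball of points moved less than $\eta$ by some nontrivial unipotent element of $\Gamma$ fixing $\xi$. These horoballs form a locally finite family with disjoint closures. So their complement $Y$ is connected and $\Gamma$-invariant.

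For $y\in Y$, let $\Sigma_y$ be the set of elements of $\Gamma$ that move $y$ less than $\eta/2$. It generates an elementary group, and we claim that $|\Sigma_y|\ll1$. There are three cases.
\begin{itemize}
\item If the group is finite, its order is bounded.
\item If it fixes a cusp point $\xi$, then the elements of $\Sigma_y$ lie in different cosets of the unipotent subgroup of the stabilizer of $\xi$, because $y\notin B_\xi$. That subgroup has bounded index, by Bieberbach's theorems.
\item Otherwise the group preserves a geodesic and contains a loxodromic element. Then some element of $\Sigma_y$, or some product of two, is loxodromic. Its translation length is less than $\eta$, which we have excluded.
\end{itemize}

Consequently, balls of radius $\eta/4$ centred on $Y/\Gamma$ have volume $\gg1$ in $\Hyp^n/\Gamma$. A maximal $\eta/2$-separated subset of $Y/\Gamma$ thus has $O(V)$ points. Since $Y/\Gamma$ is connected, its diameter in $\Hyp^n/\Gamma$ is $O(V)$. So the translates of an open ball of radius $O(V)$ about a point $o\in Y$ cover the connected set $Y$. It follows that $\Gamma$ is generated by the elements that move $o$ a distance $O(V)$.

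Suppose that all products of at most $L(N)$ of these generators had integral eigenvalues. Then Theorem~\ref{shirshov} would give the same for all of $\Gamma$, and $\Gamma$ would be arithmetic. So one of these products has $\rho>1$. It is loxodromic, with translation length $O(V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Part (2) is Theorem~\ref{facts}(3) together with Lemmas~\ref{sl2irr}, \ref{highirr} and~\ref{su21}. Since $V\gg_G1$, it implies (1) for lattices that are not quasi-arithmetic. For the remaining lattices, (1) follows from Theorem~\ref{C} and Lemma~\ref{volume}.
\end{proof}

\section{Proof of Theorem~\ref{B}}

Let $n\ge2$, and let $\Hyp^n$ be the hyperbolic space of the form $f=-x_0^2+x_1^2+\dots+x_n^2$, with bilinear form $\langle\cdot,\cdot\rangle$. We work in the group $\mathrm O^+(f)$ of its isometries. For $n=2,3$, passing from $\SL(2,F)$ to $\SO_0(n,1)$ squares both $\lambda(\gamma)$ and $\rho(\gamma)$, so it does not change $\theta$.

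\subsection{Turning walls into mirrors}
Let $\Theta$ be a lattice that preserves a locally finite family of pairwise disjoint hyperplanes. Let $P$ be a \emph{chamber}, that is, the closure of a component of their complement. Let $\Delta$ be the stabilizer of $P$ in $\Theta$.

By Poincar\'e's theorem, the reflections in the walls of $P$ generate a free product $W$ of groups of order two, with fundamental domain $P$. So $W\rtimes\Delta$ is a lattice with quotient $P/\Delta$, and its covolume is at most that of $\Theta$. We call it the \emph{mirror group} of $P$.

Let $\gamma=r_1\cdots r_l\delta$, where $\delta\in\Delta$, the word is reduced, and $r_i$ is the reflection in the wall $H_i$ of $P$. The hyperplanes $r_1\cdots r_{i-1}H_i$ separate $P$ from $\gamma P$ in this order. Hence
\begin{equation}\label{walls}
\dist(P,\gamma P)\ge\sum_{i<l}\dist(H_i,H_{i+1}).
\end{equation}

\subsection{Two distant families of walls}
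Consider the vectors
\[
v_a=(0,1,0,0,\dots),\qquad v_b=(2,2,1,0,\dots),\qquad v_c=(1,2,0,0,\dots),
\]
with orthogonal hyperplanes $H_a,H_b,H_c$ and reflections $r_a,r_b,r_c$. We have $f(v_a)=f(v_b)=1$ and $f(v_c)=3$, and the three mixed products equal $2$.

Let $\Gamma(6)$ be the principal congruence subgroup of level $6$ in $\mathrm O^+(f,\Z)$. Call the $\Gamma(6)$-translates of the three hyperplanes \emph{walls of type} $a$, $b$ and $c$. The products of their normal vectors are unchanged modulo $6$, so they cannot decrease in absolute value. This gives three facts.
\begin{itemize}
\item Any two distinct walls are disjoint.
\item Walls of types $a$ and $b$ are at distance at least $\operatorname{arccosh}2>1$.
\item Among all walls of types $a$ and $b$, both $H_a$ and $H_b$ are at minimal distance from $H_c$.
\end{itemize}

Let $P$ be the chamber containing $H_c$ for the family of walls of types $a$ and $b$. By the third fact, $H_a$ and $H_b$ are walls of $P$. Let $\Theta\subset\mathrm O^+(f,\Z)$ be the mirror group of $P$, formed from $\Gamma(6)$.

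There is a surjection $\pi\colon\Theta\to\Z/2*\Z/2$ that kills the stabilizer of $P$ and sends each wall reflection to the generator given by its type. Write $|\cdot|$ for word length in the target. By \eqref{walls},
\[
\dist(P,\gamma P)\ge|\pi(\gamma)|-1\qquad(\gamma\in\Theta).
\]

Reduction modulo $6$ factors through $\pi$. Choose $e\geq1$ with $s=(r_ar_b)^e\in\Gamma(6)$. For $m\ge1$ put
\[
\Theta_m=\pi^{-1}\big(\langle\pi(s)^{2m}\rangle\big)\subset\Gamma(6).
\]
This subgroup has index $4em$ in $\Theta$. Since $H_a,H_c\subset P$, we have
\begin{equation}\label{far}
\dist(\gamma H_a,\gamma's^mH_c)\ge|\pi(\gamma^{-1}\gamma's^m)|-1\ge2em-1\ge m\qquad(\gamma,\gamma'\in\Theta_m).
\end{equation}

\subsection{The lattices}
Consider the family of $\Theta_m$-translates of $H_a$ and $s^mH_c$. These are walls of types $a$ and $c$. Since $\Hyp^n$ is connected, some chamber $Q$ has walls of both types, and we may assume that $H_a$ is one of them. Let $\Gamma_m$ be the orientation-preserving subgroup of the mirror group of $Q$, formed from $\Theta_m$. Its covolume is $O(m)$.

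The lattice $\Gamma_m$ is nonuniform. Indeed, $H_a$ contains a ray towards the rational isotropic vector $(1,0,1,0,\dots)$, and this ray diverges modulo $\mathrm O^+(f,\Z)$. So $Q$ is not compact modulo its stabilizer.

It is quasi-arithmetic, because it lies in $\mathrm O(f,\Q)$. Let $v$ and $v'$ be the normal vectors of walls of $Q$ of types $a$ and $c$. The product of the two reflections has trace $n-3+\frac43\langle v,v'\rangle^2$. This is not an integer, since $\langle v,v'\rangle\equiv2\pmod 6$. So $\Gamma_m$ is not arithmetic.

It remains to bound $\theta(\Gamma_m)$. Reflections of type $a$ and elements of $\Theta_m$ are integral. Both $r_c$ and $\Gamma(6)$ preserve the lattice $\Z^{n+1}+\frac13\Z v_c$. So any product of reflections of type $c$ has entries in $\frac13\Z$.

Fix $o\in Q$, and write $\gamma\in\Gamma_m$ as $r_1\cdots r_l\delta$. By \eqref{walls} and \eqref{far}, the type of $r_i$ changes at most $\dist(o,\gamma o)/m$ times. Therefore
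\[
\den(\gamma)\le3^{\,1+\dist(o,\gamma o)/m}.
\]
Apply this to the powers of a loxodromic $\gamma$, whose translation length is $\log\lambda(\gamma)$. By \eqref{rhoden}, we get $\theta(\Gamma_m)\le(\log3)/m$.

Given a large $V$, choose $m\asymp V$ such that $\Gamma_m$ has covolume at most $V$. Lemma~\ref{upper} with $\epsilon=1/m$ now proves Theorem~\ref{B}.\qed

\section{A corollary}

\begin{corollary}
Let $\Gamma<G$ be a nonuniform lattice of covolume $V$. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ is arithmetic;
\item $\Tr(\Gamma)$ has the B-C property;
\item $\cN_\Gamma(T)\le T^{d+\kappa/(2V)}$ for some sequence of values $T\to\infty$.
\end{enumerate}
If $G$ is real hyperbolic, the equivalence fails when $\kappa$ is replaced by a sufficiently large constant.
\end{corollary}
\begin{proof}
Lemma~\ref{upper} shows that (1) implies (2), and (2) clearly implies (3). Theorem~\ref{A} shows that (3) implies (1). The last assertion follows from Theorem~\ref{B}.
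\end{proof}

For Fuchsian groups, the relation $|\tr\gamma|=2\cosh(\ell/2)$ turns these results into statements about lengths. A non-arithmetic cusped hyperbolic surface of area $V$ has at least $\exp\big((\frac12+\frac{\kappa}{2V}-o(1))L\big)$ different lengths of closed geodesics up to $L$. Unless it is one of the countably many quasi-arithmetic surfaces, it has at least $\exp\big((\frac23-o(1))L\big)$.

\end{document}
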